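\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\cO{\mathcal O}
\def\cI{\mathcal I}
\def\cA{\mathcal A}
\def\cL{\mathcal L}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\BE{\mathbf E}
\def\fc{\mathfrak c}
\def\fm{\mathfrak m}
\def\Hilb{\mathrm{Hilb}}
\def\Ch{\mathrm{Ch}}
\def\Conf{\mathrm{Conf}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Number of components of the Hilbert scheme of smooth space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
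\maketitle

\begin{abstract}
The Hilbert scheme $H_d$ classifies smooth connected curves of degree $d$ in
complex projective $3$-space. Its irreducible components are the maximal
families of such curves. We attach components of $H_d$ to $3$-uniform
hypergraphs, and obtain at least $\exp(c_1d^{3/2})$ of them. We also prove that
the Chow variety of $1$-cycles of degree $d$ has at most
$\exp(c_2d^{3/2}\log d)$ components. Hence, both spaces have
$\exp(d^{3/2+o(1)})$ irreducible components.
\end{abstract}


\section{Introduction}

\subsection*{Families of space curves}
Let $H_{d,g}$ be the Hilbert scheme of smooth connected curves of degree $d$ and
genus $g$ in $\P^3$, and put
\[
H_d=\bigsqcup_g H_{d,g}.
\]
Let $\Ch_d$ be the Chow variety of effective $1$-cycles of degree $d$ in $\P^3$.
We write $\irr(\,\cdot\,)$ for the number of irreducible components.

The classification of space curves, begun by Halphen and Noether, asks for the
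components of $H_d$. Gruson and Peskine determined when $H_{d,g}$ is non-empty
\cite{gp}, and Ein proved that it is irreducible for $d\geq g+3$ \cite{ein}. In
general the components have not been listed, and their number is unknown (see
\cite{hu} for $\Ch_d$). Estimates for such numbers are used to make finiteness
theorems effective \cite{ca,gu,hw,kw}.

\subsection*{Growth of $\irr(H_d)$}
In this work, we determine how fast the number of families grows with the
degree.

\smallskip
\noindent
{\bf Theorem.} {\it There are constants $c_1,c_2>0$ such that, for all
sufficiently large $d$,}
\[
\exp(c_1d^{3/2})\ \leq\ \irr(H_d)\ \leq\ \irr(\Ch_d)\ \leq\
\exp(c_2d^{3/2}\log d).
\]

For the lower bound, we take curves in $n$ general planes and five further
complete intersections, all defined by equations of degree $O(n)$. Given a set
$\BE$ of triples of planes, we make eight of these curves pass through the
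common point of each triple. Such a point imposes $13$ conditions, whereas any
way of splitting it in a flat family imposes at least $14$. The hypergraph $\BE$
is therefore an invariant of a component of the Hilbert scheme. Eight links
carry this component to a component of $H_d$ with $d=O(n^2)$.

For the upper bound, we recover every integral curve by linear algebra from
$O(d^{3/2})$ parameters. For curves of small genus, the parameters are plane
projections. A curve of large genus moves in a linear system on a surface of
degree $O(\sqrt d)$, and we encode that system by curves of small genus.

\subsection*{Earlier bounds versus the exponent $3/2$}
Ellia, Hirschowitz and Mezzetti proved that $\irr(H_{d,g})$ is not bounded by a
polynomial in $d$ and $g$ \cite{ehm}. We know of no earlier lower bound which is
even exponential in $d$. For comparison, arithmetically Cohen--Macaulay curves
give at most one component for each Hilbert function \cite{el}, hence only
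$\exp(O(\sqrt d))$ components. In the other direction, the estimates of
Catanese, Koll\'ar and Guerra (\cite{ca}, \cite[I.3.28]{ko}, \cite{gu}; see also
\cite{cgm}) give $\irr(\Ch_d)\leq\exp(O(d^2\log d))$. The factor $d^2$ is the
order of the dimension of $\Ch_d$ \cite{eh}.

Several of our tools have precedents. Comparing the dimension of a family of
singular curves with that of its possible generizations goes back to Mumford and
Pinkham \cite{mu,pi}. Vakil used incidence configurations to produce pathologies
of Hilbert schemes \cite{va}. Smoothing by general links is due to Peskine and
Szpiro \cite{ps}, and the transfer of components by links to Kleppe \cite{kl}.
Our upper bound keeps the use of B\'ezout's theorem from \cite{ca,ko}. It also
uses the subtraction of plane sections familiar from biliaison \cite{mdp}, and
the classical description of linear systems by adjoints.

However, our two bounds still differ by a factor $\log d$ in the exponent. We do
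not know whether this factor can be removed.

\subsection*{Plan of this paper}
Section \ref{s_basic} collects the facts on parameter spaces of curves that we
need. In Section \ref{s_conf}, we introduce configurations of complete
intersections and their hypergraphs. In Section \ref{s_def}, we deform them. The
lower bound is proved in Section \ref{s_lower}. In Section \ref{s_systems}, we
count the families of cycles which come from linear systems with parameters.
Finally, Section \ref{s_upper} gives the upper bound.

\subsection*{Notation/Convention}
We work over $\C$. The space of forms of degree $k$ on $\P^3$ is $P_k$, and
$\Hilb$ is the full Hilbert scheme of $\P^3$. A curve has pure dimension one and
no embedded points. The genus of an integral curve is its geometric genus. All
constants implied by $O(\,\cdot\,)$ are absolute.


\section{Space curves and their parameter spaces}
\label{s_basic}

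The material of this section is standard. We state it in the form used later.

\subsection{Hilbert scheme and Chow variety}
A cycle $\Gamma\in\Ch_d$ is represented by its Chow form $R_\Gamma(u,v)$, a form
of total degree $2d$ in the eight coefficients of two linear forms $u,v$. Chow
forms of integral curves are irreducible, and
$R_{\Gamma+\Gamma'}=R_\Gamma R_{\Gamma'}$. For coprime forms $F,G$, the Chow form
of the cycle $[F=G=0]$ is the resultant $\Res(F,G,u,v)$. The map from $\Hilb$ to
the Chow variety is injective on the open set of reduced curves (see
\cite[Chapter I]{ko}).

\begin{lem}[Hironaka, {\cite[III.9.12]{ha}}]
\label{l_hir}
Let $T$ be a smooth curve and $\cD\subset\P^3\times T$ an integral surface
dominating $T$. If a fiber $\cD_0$ is generically reduced and has smooth
support, then it is reduced.
\end{lem}

\begin{lem}
\label{l_hc}
The preimage in $H_d$ of a closed irreducible subset $Z\subset\Ch_d$ is empty or
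irreducible. In particular, $\irr(H_d)\leq\irr(\Ch_d)$.
\end{lem}

\begin{proof}
Let $C$ be in the preimage. Choose a smooth pointed curve $(T,0)\to(Z,C)$ whose
other points lie in a prescribed dense open subset of $Z$. Since $C$ is integral
and has multiplicity one, the family of cycles over $T$ is an integral surface
whose fiber at $0$ is generically reduced with support $C$. By Lemma
\ref{l_hir}, the map $T\to Z$ lifts near $0$ to $H_d$, with $0\mapsto C$. So $C$
lies on a component of the preimage which dominates $Z$. There is only one such
component, because $H_d\to\Ch_d$ is injective.
\end{proof}

\subsection{Regularity}

\begin{lem}
\label{l_reg}
If forms of degree $k$ generate the ideal sheaf $\cI_C$ of a curve $C$ outside a
finite set, then $\cI_C$ is $3k$-regular.
\end{lem}

\begin{proof}
Let $\mathcal J\subset\cI_C$ be the ideal sheaf generated by these forms. Their
Koszul complex $\cdots\to K_1\to K_0\to\mathcal J\to0$ is exact outside a set of
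dimension one, and $K_i$ is a sum of copies of $\cO(-(i+1)k)$. By \cite[Lemma
1.6]{glp}, we have $H^i(\mathcal J(j))=0$ for $i\geq1$ and $j\geq3k-3$. The same
holds for $\cI_C$, since $\cI_C/\mathcal J$ has finite support.
\end{proof}

\subsection{Linked curves}
Let $C$ be a curve which is properly contained in a complete intersection $X$ of
two surfaces of degree $a$. The {\it linked curve} $C'$ is defined by
$\cI_{C'}=\cI_X:\cI_C$.

\begin{thm}[Peskine \& Szpiro, Rao, Kleppe, \cite{ps,ra,kl}]
\label{t_link}
(a) $C'$ is a curve of degree $a^2-\deg C$, the curve linked to $C'$ by $X$ is
$C$, and $\cI_C/\cI_X\cong\omega_{C'}(4-2a)$.

(b) $H^1(\cI_{C'}(j))$ is dual to $H^1(\cI_C(2a-4-j))$.

(c) If $C$ and $X$ vary in flat families, then so does $C'$.
\end{thm}

\subsection{Severi varieties}
Let $V_{a,g}$ be the closure of the set of integral plane curves of degree $a$
and genus $g$, in the projective space of ternary forms of degree $a$.

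\begin{thm}[Arbarello \& Cornalba, Zariski, \cite{ac,za}]
$V_{a,g}$ has pure dimension $3a+g-1$, and nodal curves are dense in it.
\end{thm}

The degree of $V_{a,g}$ is given by the formula of Brugall\'e and Mikhalkin
(\cite{bm}, \cite[Theorem 1.6]{fm}). It is a sum over certain graphs on
$\{1,\dots,a\}$, which have $a+g-1$ edges with weights in $\{1,\dots,a\}$. A
graph contributes the product of its squared weights times the number of its
markings, and a marking is given by an ordering of $3a+g-1$ objects. There are
at most $a^{3(a+g)}$ such graphs. Since $g\leq a^2$, we get
\begin{equation}
\label{e_sev}
\deg V_{a,g}\ \leq\ a^{5(a+g)}(3a+g-1)!\ \leq\ (2a)^{11(a+g)}.
\end{equation}


\section{Configurations of complete intersections}
\label{s_conf}

In this section, we construct reducible curves with prescribed incidences, and
count their parameters.

Fix $n\geq4$, put $m=28n$, and fix an integer $d_0$ with
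$8m^2\leq d_0\leq9m^2$. We choose pairs $(a_i,b_i)$, $1\leq i\leq n+5$, such that
\[
(a_i,b_i)=(1,m)\ \ (i\leq n),\qquad m\leq a_i\leq b_i\leq6m\ \ (i>n),\qquad
\sum a_ib_i=d_0 .
\]
To do so, take $(m,m)$ three times, $(m,u)$ and $(m+1,v)$. Here
$v\in[m+1,2m]$ is congruent to $d_0$ modulo $m$, and $u\in[m,6m]$ is determined
by the sum.

\subsection{Configurations and their weights}

\begin{defn}
A {\it configuration} is a collection $(f_i,g_i)\in P_{a_i}\times P_{b_i}$,
$1\leq i\leq n+5$, such that
\begin{itemize}
\item the schemes $C_i=\{f_i=g_i=0\}$ are distinct smooth curves;
\item no four of the planes $\Pi_i=\{f_i=0\}$, $i\leq n$, have a common point.
\end{itemize}
Its {\it union} is the reduced curve $C=\bigcup C_i$.
\end{defn}

Configurations form an open subset $\Conf$ of a vector space. The non-empty
fibers of the map $\Conf\to\Ch_{d_0}$ all have the same dimension. Let $N$ be
the dimension of its image.

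For $q\in\Sing C$, let $\mu(q)$ be the number of curves $C_i$ through $q$. The
{\it weight} of the configuration is
\[
\sum_{q\in\Sing C}(2\mu(q)-3).
\]
The configuration is {\it independent} if the points of $\Sing C$ impose
independent conditions on $P_m$.

\begin{lem}
\label{l_weight}
The unions of independent configurations of weight $w$ form a constructible set
of dimension at most $N-w$.
\end{lem}

\begin{proof}
Fix the number of singular points and, for each of them, the indices of the
curves through it. There are finitely many choices. Let $\nu(q)\leq3$ be the
number of indices $i\leq n$ at $q$. We first choose the linear forms
$f_1,\dots,f_n$. Then each point $q$ depends on $3-\nu(q)$ parameters. The
remaining forms have degree at least $m$, so they are subject to
$\sum_q(2\mu(q)-\nu(q))$ independent linear conditions. Hence, our configurations
have codimension at least $w$ in $\Conf$. They form a union of fibers of
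$\Conf\to\Ch_{d_0}$, and the claim follows.
\end{proof}

\subsection{Singular points with general tangents}
We call a finite subset of $\P^2$ {\it uniform} if any $\mu$ of its points impose
$\min(\mu,\binom{k+2}2)$ conditions on forms of degree $k$, for all $\mu$ and
$k$. This is a non-empty open condition on eight points. Put
$\delta_\mu=\sum_{k\geq0}\max(0,\mu-\binom{k+2}2)$, so that
\begin{equation}
\label{e_table}
\begin{array}{c|ccccccc}
\mu&2&3&4&5&6&7&8\\ \hline
\delta_\mu&1&2&4&6&8&11&14\\
2\mu-3&1&3&5&7&9&11&13
\end{array}
\end{equation}
For a point $q$ of a reduced curve, $\delta(q)$ denotes the colength of the local
ring in its normalization.

\begin{lem}
\label{l_delta}
Let $q$ be a point with $\mu$ smooth branches whose tangent directions are
distinct and uniform. Then $\delta(q)\leq\delta_\mu$, and $\delta(q)=14$ if
$\mu=8$.
\end{lem}

\begin{proof}
A general affine coordinate $x$ centered at $q$ is a parameter on each branch.
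So the completed normalization is $\C[[x]]^\mu$. The homogeneous polynomials of
degree $k$ in the affine coordinates have leading terms which span a subspace of
dimension $\min(\mu,\binom{k+2}2)$ in $x^k\C^\mu$. This gives
$\delta(q)\leq\delta_\mu$. For $\mu=8$, the image of the local ring in the
$24$-dimensional space $(\C[[x]]/x^3)^8$ has dimension at most $10$.
\end{proof}

\subsection{Hypergraphs of configurations}
For a three-element set $e\subset\{1,\dots,n\}$, let $p_e$ be the common point of
the planes $\Pi_i$, $i\in e$. Let $\Xi$ be the union, over all such $e$, of the
schemes defined by $\fm_{p_e}^{28}$.

\begin{lem}
\label{l_interp}
Every subscheme of $\Xi$ imposes independent conditions on $P_k$ for
$k\geq m-4$.
\end{lem}

\begin{proof}
The form $\prod_{i\leq n,\ i\notin e}f_i^{28}$ is a unit at $p_e$ and vanishes on
the other components of $\Xi$. Its products with $P_{27}$ give all sections on
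the component at $p_e$. Their degree is $28(n-3)+27\leq m-4$.
\end{proof}

A {\it hypergraph} will mean a set $\BE$ of three-element subsets of
$\{1,\dots,n\}$.

\begin{defn}
A configuration has {\it type $\BE$} if $\Sing C=\{p_e\mid e\in\BE\}$ and each of
these points $p_e$ lies on the eight curves $C_i$ with $i\in e$ or $i>n$. It is
{\it transversal} if moreover, at each of these points,
\begin{itemize}
\item the eight tangent directions are distinct and uniform;
\item for each of the eight curves $C_i$, the form $f_i$ has a simple zero on the
other seven.
\end{itemize}
\end{defn}

The union of a configuration of type $\BE$ determines $\BE$ up to isomorphism.
Indeed, $C_1,\dots,C_n$ are its plane components, and $\BE$ lists the triples of
them which have a common point.

\begin{lem}
\label{l_exist}
The unions of transversal configurations of type $\BE$ form a non-empty
constructible set of dimension at least $N-13|\BE|$. They all have the same
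Hilbert polynomial.
\end{lem}

\begin{proof}
Choose the planes. Put $\Sigma_i=\{p_e\mid i\in e\in\BE\}$ for $i\leq n$, and
$\Sigma_i=\{p_e\mid e\in\BE\}$ for $i>n$. We require $f_i$ and $g_i$ to vanish on
$\Sigma_i$. By Lemma \ref{l_interp}, these are $(3+10)|\BE|$ independent linear
conditions on the non-linear forms. So the solutions, with varying planes, form
an irreducible variety of codimension $13|\BE|$. We check that a general solution
is a transversal configuration of type $\BE$.

By Lemma \ref{l_interp}, the ideal sheaf of $\Sigma_i$ is $m$-regular. So the
forms of a given degree $\geq m$ through $\Sigma_i$ have no other base point.
Moreover, their differentials on $\Sigma_i$ are arbitrary. Hence $C_i$ is smooth,
by Bertini's theorem. For $j\ne i$, the set $C_j\cap\{f_i=0\}$ is finite, and
$g_i$ does not vanish at its points outside $\Sigma_i$. By symmetry,
$C_i\cap C_j=\Sigma_i\cap\Sigma_j$.

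At $p_e$, three tangent directions are general in their respective planes, so
they are linearly independent. The other five are cut out by general pairs of
covectors. Since any two non-collinear triples in $\P^2$ are projectively
equivalent, the eight directions are uniform. The condition on the $f_i$ holds
by the same generality.

Finally, $\chi(\cO_C)=\sum\chi(\cO_{C_i})-14|\BE|$ by Lemma \ref{l_delta}.
\end{proof}


\section{Deformations of configurations}
\label{s_def}

In this section, we show that the curves $C_i$ cannot merge in a flat family,
and deduce that each hypergraph determines a component of $\Hilb$.

\subsection{Deformations of the curves $C_i$}

\begin{lem}
\label{l_rigid}
Let $C$ be the union of a transversal configuration, and let
$\cC\subset\P^3\times T$ be a flat family over a smooth curve with $\cC_0=C$.
After a finite base change and shrinking of $T$, the fibers $\cC_t$ are the unions
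of a family of configurations which extends the given one.
\end{lem}

\begin{proof}
We may assume that all fibers are reduced curves, and that the components of the
generic fiber are geometrically irreducible. Let $t$ be a local parameter at $0$.
The surface $\cC$ is smooth at the smooth points of $C$. So each $C_i$ lies on a
unique component $\cD$ of $\cC$, every component arises in this way, and $t$
vanishes to order one along $C_i$.

Let $\Theta=7\sum_{p\in\Sigma_i}p$, a divisor on $C_i$. It is a subscheme of
$\Xi$, so it imposes independent conditions on the sections of
$\cO_{C_i}(b_i-4)=\omega_{C_i}(-a_i)$. By the Riemann--Roch theorem,
\begin{equation}
\label{e_rr}
H^0(\cO_{C_i}(a_i)(\Theta))=H^0(\cO_{C_i}(a_i)).
\end{equation}
Every element of the right side comes from $P_{a_i}$, since $C_i$ is a complete
intersection.

We construct $h_k\in P_{a_i}[t]$, $k\geq1$, such that $h_k|_\cD$ vanishes to order
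at least $k$ along $C_i$ and $h_{k+1}\equiv h_k$ modulo $t^k$. Start with
$h_1=f_i$. Given $h_k$, let $\psi$ be the restriction of $h_k/t^k$ to $C_i$. It is
a rational section of $\cO_{C_i}(a_i)$, and we bound its poles.

Let $p\in C_i$. Choose an affine coordinate $x$ which is a parameter on every
branch of $C$ at $p$. The germ $(x,t):(\cD,p)\to(\C^2,0)$ is finite. Over a point
$(x,0)$ with $x\ne0$ it is unramified, with one sheet for each branch of $\cD_0$.
The norm of $h_k$, that is, the product of its values on all sheets, is
holomorphic near $0$ and divisible by $t^k$. On $t=0$, the quotient equals
\[
\psi(x)\cdot\prod_{j\ne i,\ p\in C_j\subset\cD_0}f_i|_{C_j}(x).
\]
The product has at most seven factors, each with a simple zero, and it is empty
if $p\notin\Sigma_i$. So the poles of $\psi$ are bounded by $\Theta$. By
(\ref{e_rr}), $\psi$ is the restriction of a form $\tilde\psi$, and we put
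$h_{k+1}=h_k-t^k\tilde\psi$.

The limit $h\in P_{a_i}[[t]]$ vanishes to infinite order along $C_i$ on
$\cD\times_T\operatorname{Spec}\C[[t]]$. This scheme is integral, since it is flat
with integral generic fiber. So $h$ vanishes on it, by Krull's intersection
theorem. Hence $f_i$ vanishes on $\cD_0$. But $\cD_0$ is connected, and $f_i$
vanishes on no other curve $C_j$ which meets $C_i$. Therefore $\cD_0$ has support
$C_i$, and $\cD_0=C_i$ by Lemma \ref{l_hir}.

Since $H^1(\cI_{C_i}(k))=0$ for all $k$, the forms $f_i,g_i$ extend to equations
of $\cD_t$ for $t$ near $0$. They define a smooth complete intersection which
contains $\cD_t$, and so is equal to it.
\end{proof}

\subsection{Components attached to hypergraphs}

\begin{prop}
\label{p_comp}
For each hypergraph $\BE$, there is an irreducible component $Z_\BE$ of $\Hilb$
whose general point is the union of a configuration of type $\BE$.
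Non-isomorphic hypergraphs give different components.
\end{prop}

\begin{proof}
By Lemma \ref{l_exist}, there is a component $Z_\BE$ of dimension at least
$N-13|\BE|$ which contains the union $C$ of a transversal configuration of type
$\BE$. By Lemma \ref{l_weight}, every sufficiently small dense open subset
$Z^\circ\subset Z_\BE$ contains no union of an independent configuration of weight
greater than $13|\BE|$. It suffices to find a curve of type $\BE$ in each such
$Z^\circ$. Then these curves form a dense constructible subset of $Z_\BE$, and
both claims follow.

Choose a smooth pointed curve $(T,0)\to(Z_\BE,C)$ which maps $T\setminus\{0\}$ to
$Z^\circ$. By Lemma \ref{l_rigid}, we may write $\cC_t=\bigcup C_i^t$. Let $t\ne0$
be close to $0$ in the classical topology. Then the singular points of $\cC_t$
are close to the points $p_e$, $e\in\BE$, and their tangent directions are
distinct and uniform.

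The schemes $C_i\cap C_j$ are reduced, so $C_i^t$ and $C_j^t$ meet at most once
near $p_e$. Hence at most $\binom82=28$ singular points are close to each $p_e$.
Every limit of the reduced schemes $\Sing\cC_t$ is therefore contained in $\Xi$.
By Lemma \ref{l_interp} and semicontinuity, the configuration at $t$ is
independent. So its weight is at most $13|\BE|$.

Let $r$ be the number of points of $\cC_t$ with $\mu(q)=8$. The numbers
$\chi(\cO_{\cC_t})$ and $\chi(\cO_{C_i^t})$ do not depend on $t$. Thus Lemma
\ref{l_delta} and (\ref{e_table}) give
\[
14|\BE|=\sum_{q\in\Sing\cC_t}\delta(q)\ \leq\
\sum_{q\in\Sing\cC_t}(2\mu(q)-3)+r\ \leq\ 13|\BE|+r .
\]
A point with $\mu(q)=8$ near $p_e$ lies on all eight curves, so it is the only
singular point there. Since $r\geq|\BE|$, there is such a point for every
$e\in\BE$. Hence the configuration at $t$ has type $\BE$.
\end{proof}


\section{Components of $H_d$}
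\label{s_lower}

In this section, we pass from configurations to smooth connected curves.

\subsection{General links}
The {\it Cohen--Macaulay type} $\tau_p(C)$ of a curve at $p$ is the minimal
number of generators of $\omega_{C,p}$. It is at most the multiplicity of $C$ at
$p$. By the Hilbert--Burch theorem, $\cI_{C,p}$ has $\tau_p(C)+1$ minimal
generators.

\begin{lem}
\label{l_link}
Let $C$ be a reduced curve such that $\cI_C$ is $(a-4)$-regular. Let $C'$ be
linked to $C$ by general $F,G\in H^0(\cI_C(a))$.

(a) $C'$ is reduced and connected, and $\cI_{C'}$ is $2a$-regular.

(b) If $p\in\Sing C'$, then $p\in\Sing C$ and $\tau_p(C')=\tau_p(C)-1$.

(c) Let $C_1',C_2'$ be obtained in this way from $C_1,C_2$, with the same $a$. If
$C_1',C_2'$ lie on a common irreducible component of $\Hilb$, then so do
$C_1,C_2$.
\end{lem}

\begin{proof}
The sheaf $\cI_C(a)$ is globally generated, and $\deg C<a^2$. We begin with (b).
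Outside $C$, the curve $C'$ is smooth by Bertini's theorem. On the smooth locus
of $C$, the pair $(F,G)$ is a general map from $\cO_C^2$ to the globally generated
bundle $(\cI_C/\cI_C^2)(a)$. So it is nowhere zero, and its determinant has simple
zeros. The curve $C'$ meets this locus only at these zeros. At such a point, after
possibly exchanging $F$ and $G$, we have $\cI_C=(F,y)$ and $G=\alpha F+\beta y$,
where $\beta|_C$ has a simple zero. Then $\cI_{C'}=(F,\beta)$, and $C'$ is smooth.

At each of the finitely many points $p\in\Sing C$, the forms $F,G$ are part of a
minimal generating set of $\cI_{C,p}$. By Theorem \ref{t_link}(a),
$\omega_{C',p}$ has $\tau_p(C)-1$ minimal generators. This proves (b), and shows
that $C'$ is reduced.

We have $H^1(\cI_C(j))=0$ for $j\geq a-4$ by regularity, and for $j<0$ because $C$
is reduced. By Theorem \ref{t_link}(b),
\[
H^1(\cI_{C'}(j))=0\qquad\text{for } j=0,\ a,\ 2a-1 .
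\]
Moreover, $H^1(\cO_{C'}(2a-2))$ is a quotient of $H^1(\cO_X(2a-2))=0$, where
$X=\{F=G=0\}$. This gives (a).

For (c), let $Z'$ be a component through $C_1'$ and $C_2'$. The curves in $Z'$
with $H^1(\cI(a))=0$ form an open set which contains both. Over it, the spaces
$H^0(\cI(a))$ form a vector bundle, by cohomology and base change. So these
curves, together with pairs of coprime equations of degree $a$, form an
irreducible variety. By Theorem \ref{t_link}(c), linking maps this variety to
$\Hilb$. The image contains $C_1$ and $C_2$.
\end{proof}

\subsection{The lower bound}

\begin{thm}
\label{t_lower}
There is $c_1>0$ such that, for every sufficiently large $d$, there is a genus
$g=O(d^{3/2})$ with $\irr(H_{d,g})\geq\exp(c_1d^{3/2})$.
\end{thm}

\begin{proof}
For each isomorphism class of hypergraphs, choose a curve $C_\BE$ of type $\BE$
which lies on $Z_\BE$ and on no other component of $\Hilb$.

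Consider the products $\prod_{i=1}^{n+5}q_i$, where $q_i\in\{f_i,g_i\}$ and
$q_i=g_i$ for at most two indices $i\leq n$. Their degrees are at most
$n+2m+30m\leq33m$. They generate the ideal of $C_\BE$ at every point which lies on
at most one curve $C_i$ and on at most two planes $\Pi_i$. To see this, take $q_j$
to be a unit for each $C_j$ which misses the point, with $q_j=f_j$ whenever
possible. By Lemma \ref{l_reg}, the ideal sheaf of $C_\BE$ is $99m$-regular.

We apply Lemma \ref{l_link} eight times, with the degrees
$\alpha_j=100\cdot3^{j-1}m$, $1\leq j\leq8$. This is allowed by part (a) of the
lemma, since $\alpha_{j+1}\geq2\alpha_j+4$. The singular points of $C_\BE$ have
multiplicity $8$, so $\tau_p\leq8$. By part (b), the last curve is smooth. It is
connected, its genus is at most $\alpha_8^3$, and its degree is
\[
d_0+\sum_{j=1}^8(-1)^j\alpha_j^2=d_0+\kappa m^2,
\]
where $\kappa$ is an absolute positive constant. By part (c) and Proposition
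\ref{p_comp}, no two of the resulting curves lie on a common component.

For large $d$, there is $n$ with $(\kappa+8)m^2\leq d\leq(\kappa+9)m^2$. Take
$d_0=d-\kappa m^2$. We obtain at least $2^{\binom n3}/n!$ components of $H_d$, all
of genus $O(n^3)$. Since $n$ has the order of $\sqrt d$, one of these genera has
the required property.
\end{proof}


\section{Linear systems with parameters}
\label{s_systems}

In this section, we count families of cycles which are defined by linear
equations. The count involves the number of parameters in the equations, while
the size of the equations enters only through its logarithm.

\subsection{Cycles of a family of linear systems}

\begin{defn}
Let $Y$ be a closed subset of an affine space, and let $D\geq2$. A {\it family of
linear systems of size $D$} over $Y$ consists of a form $F_y\in P_s$ and a linear
map $M_y:P_k\oplus\C^p\to\C^q$, both polynomial in $y\in Y$. We require that
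$s,k\geq1$, and that $s,k,p,q$ and the degrees in $y$ are at most $D$.
\end{defn}

Let $V_y$ be the projection of $\ker M_y$ to $P_k$. We call $y$ {\it admissible}
if $F_y$ is irreducible and $V_y\not\subset(F_y)$. In this case, let $\Phi_y$ be
the largest cycle contained in $[F_y=G=0]$ for all $G\in V_y\setminus(F_y)$. The
{\it cycles of the family} are
\[
\Phi_y\quad\text{and}\quad[F_y=G=0]-\Phi_y,\qquad
y\text{ admissible},\ G\in V_y\setminus(F_y).
\]
We write $\deg Y$ for the sum of the degrees of the components of $Y$.

\begin{lem}
\label{l_count}
The cycles of a family of size $D$ over $Y$ are covered by at most
$\deg Y\cdot D^{O(\dim Y+1)}$ irreducible subsets of Chow varieties.
\end{lem}

\begin{proof}
Let $Y_{r,e}$ be the set of admissible $y$ such that $M_y$ has rank $r$ and
$\deg\Phi_y=e$. There are $D^{O(1)}$ pairs $(r,e)$, and we fix one.

By Cramer's rule, the kernel of a matrix of rank $r$ is spanned by a fixed list
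of vectors whose entries are zero or signed $r\times r$ minors. Let $G_\lambda(y)$
be the projection to $P_k$ of their linear combination with coefficients
$\lambda$. Put
\[
R_\lambda(y)=\Res(F_y,G_\lambda(y),u,v).
\]
This is a form of degree $2sk$ in eight variables, and it has degree $D^{O(1)}$
in $y$.

Let $y$ be admissible and of rank $r$. We claim that $\deg\Phi_y\geq e$ if and
only if, for all $\lambda,\lambda'$, the map
\begin{equation}
\label{e_syl}
(A,B)\mapsto AR_\lambda(y)-BR_{\lambda'}(y),\qquad\deg A=\deg B=2(sk-e),
\end{equation}
is not injective. Indeed, for non-zero $R_\lambda(y)$ and $R_{\lambda'}(y)$, this
says that their greatest common divisor has degree at least $2e$. It is always
divisible by the Chow form of $\Phi_y$. It is equal to that form when $\lambda$ is
fixed and $\lambda'$ is general, since the multiplicity of a given curve in
$[F_y=G=0]$ is upper semicontinuous in $G$.

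Consider the closed subset of $Y$ defined by the minors of $M_y$ of order $r+1$
and by the non-injectivity of all the maps (\ref{e_syl}). Its equations have
degree at most $D'=D^{O(1)}$. By B\'ezout's inequality \cite[Proposition
2.3]{hs}, it has at most $\deg Y\cdot (D')^{\dim Y}$ irreducible components,
whatever the number of equations. The set $Y_{r,e}$ is open in it. Indeed, the
remaining conditions are that the rank is at least $r$, that $F_y$ is
irreducible, that some $R_\lambda(y)$ is non-zero, and that the closed condition
for $e+1$ fails. So the same bound holds for $Y_{r,e}$.

The kernels form a vector bundle over $Y_{r,e}$. Let $K$ be its open subset where
the projection $G\in P_k$ is not divisible by $F_y$. In
$K\times\Ch_e\times\Ch_{sk-e}$, the conditions
\[
R_\Phi\text{ divides every }R_\lambda(y),\qquad\Phi+\Gamma=[F_y=G=0]
\]
on $(\Phi,\Gamma)$ define a closed subset. Its projection to $K$ is closed and
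bijective, hence a homeomorphism. So it has no more components than $Y_{r,e}$.
Their images in the two Chow varieties give the required cover.
\end{proof}

\subsection{Cones and curves of small genus}
A {\it cone} is a form
\[
f=\prod_jp_j(L_0,L_1,L_2)^{e_j},
\]
where $L_0,L_1,L_2\in P_a$ and $p_j$ lies in the affine cone over $V_{d_j,g_j}$.
The empty product is allowed. Its {\it numerical type} is the list of the integers
$a,d_j,g_j,e_j$, and its {\it length} is $w=\sum(d_j+g_j)$. For a fixed numerical
type, the data $(L_i,p_j)$ range over a closed subset $Y$ of an affine space. By
(\ref{e_sev}),
\begin{equation}
\label{e_cone}
\dim Y\leq3\dim P_a+3w,\qquad\deg Y\leq(2w)^{11w}.
\end{equation}

\begin{prop}
\label{p_small}
The integral curves of degree $d$ and genus $g$ are covered by $(2d)^{O(d+g)}$
irreducible subsets of $\Ch_d$.
\end{prop}

\begin{proof}
Let $f_1,f_2,f_3$ be the equations of the ordinary cones over such a curve $C$
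with three general vertices. They are cones in the above sense, with $a=1$ and a
single factor in $V_{d,g}$. The form $f_1$ is irreducible. The cycle
$[f_1=f_2=0]$ contains $C$ with multiplicity one, and $f_3$ vanishes on none of
its other components. So $C=\Phi_y$ for $F_y=f_1$ and
$M_y(G,\alpha,\beta)=G-\alpha f_2-\beta f_3$. Now apply Lemma \ref{l_count} and
(\ref{e_cone}).
\end{proof}


\section{Components of $\Ch_d$}
\label{s_upper}

In this section, we treat curves of large genus and complete the upper bound.

\subsection{Surfaces of minimal degree through a curve}
Let $C$ be an integral curve of degree $d$, and let $S=\{F=0\}$ be a surface of
minimal degree $s$ through $C$. The curve imposes at most $kd+1$ conditions on
$P_k$, so
\[
s\leq\lceil\sqrt{6d}\,\rceil .
\]
By minimality, $F$ is irreducible and $C\not\subset\Sing S$. The surface $S$ need
not be normal.

Let $\nu:X\to S$ be the normalization, and let $H$ be the class of a plane
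section. Divisors on $X$ are Weil divisors, and their degrees are taken with
respect to $H$. We regard $C$ as a prime divisor on $X$. Let $B_1,\dots,B_l$ be
the prime divisors over $\Sing S$. For a space $U$ of forms, not all zero on $S$,
let $\fix U$ be the largest divisor contained in $\dv G$ for all
$G\in U\setminus(F)$. Then $\fix(UU')=\fix U+\fix U'$.

\begin{lem}
\label{l_descent}
If the genus of $C$ is greater than $sd$, then $C\sim D+jH$ with $j\geq1$ and $D$
effective, where the genera of the components of $D$ other than the $B_i$ have
sum at most $sd$.
\end{lem}

\begin{proof}
Let $j\geq0$ be maximal such that $|C-jH|$ is non-empty, and let $D$ be any of its
members. Let $D'\subset S$ be the reduced image of the components of $D$ other
than the $B_i$. Since $H^1(\cO_S(s-3))=0$ and $\omega_S=\cO_S(s-4)$, we have an
injection
\[
H^1(\cO_{D'}(s-3))\hookrightarrow H^2(\cI_{D'/S}(s-3))
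=\operatorname{Hom}(\cI_{D'/S},\cO_S(-1))^* .
\]
A non-zero homomorphism is a rational section $\varphi$ of $\cO_S(-1)$ with
$\dv\varphi+D\geq0$ on $X$, because $S$ is smooth at the generic points of $D'$.
This contradicts the maximality of $j$. Hence $H^1(\cO_{D'}(s-3))=0$, and so
$h^1(\cO_{D'})\leq s\deg D'\leq sd$. The sum of the genera of the components of
$D'$ is at most $h^1(\cO_{D'})$. Finally, $j=0$ is impossible, since we could then
take $D=C$.
\end{proof}

\subsection{Adjoint forms}
Let $\fc\subset\cO_S$ be the conductor. By duality for the finite map $\nu$, we
have $\nu_*\omega_X=\fc(s-4)$, and $\fc=\nu_*\cO_X(-\Delta)$ for an effective
divisor $\Delta$ supported on the $B_i$. Let $\cA\subset P_{s-1}$ be the space of
forms in $\fc$, and put $\cL=\cA\cdot P_1\subset P_s$. For a point $\eta\in S$ of
codimension one, let $\tilde\cO_\eta$ be the normalization of the local ring
$\cO_\eta$.

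\begin{lem}
\label{l_adj}
(a) We have $\fix\cA=\fix\cL=\Delta$, and the moving part of $\cL$ embeds the
complement of a finite subset of $X$.

(b) The degrees of the images of the $B_i$ under this embedding have sum at most
$s^3$. Their genera have sum at most $2s^3$.

(c) For general $A_0,A_1\in\cA$, we have $\fix\langle A_0,A_1\rangle=\Delta$, and
the $\cO_\eta$-module generated by $\langle A_0,A_1\rangle^s$ is an
$\tilde\cO_\eta$-module for every $\eta$.
\end{lem}

\begin{proof}
Let $\tilde X\to X$ be a resolution on which the strict transform $\tilde B$ of
$\bigcup B_i$ is smooth, and let $\pi:\tilde X\to S$ be the composite map.

(a) By the vanishing theorems of Grauert--Riemenschneider and Kawamata--Viehweg,
\[
H^i(S,\pi_*\omega_{\tilde X}(k))=H^i(\tilde X,\omega_{\tilde X}(k))=0
\qquad(i,k\geq1).
\]
So $\pi_*\omega_{\tilde X}$ is $3$-regular. It is contained in $\fc(s-4)$, with
equality outside a finite set. Hence $\cA$ generates $\fc(s-1)$ as an
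$\cO_S$-module outside a finite set. Enlarge this set by the images of the
singular points of $X$. Near any other point, the functions $\cA/A_0$ generate the
$\cO_S$-module $\nu_*\cO_X$, for a suitable $A_0\in\cA$. So $\nu$ and the moving
part of $\cA$ together give an embedding there. Composing with the Segre embedding
proves (a).

(b) Let $F'$ be a general linear combination of the partial derivatives of $F$. It
vanishes on every $B_i$. For general $L\in\cL$, the divisor $\dv L-\Delta$ has
degree at most $s^2$ and contains no $B_i$. So $F'$ has at most $s^3$ zeros on it.
These zeros include the points of a general hyperplane section of the image of
$\bigcup B_i$. This bounds the degrees.

Since $H^1(\omega_{\tilde X}(1))=0$, the space
$H^0(\omega_{\tilde X}(\tilde B)(1))$ maps onto $H^0(\omega_{\tilde B}(1))$. The
dimension of the latter is at least the sum of the genera. Multiplication by $F'$
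embeds the former in $H^0(\omega_{\tilde X}(s))\subset H^0(\cO_S(2s-4))$, which has
dimension at most $2s^3$.

(c) The first claim follows from (a). For the second, only the finitely many
$\eta\in\Sing S$ matter. Let $K$ be the residue field of $\cO_\eta$. The
$K$-algebra $\tilde\cO_\eta/\fm_\eta\tilde\cO_\eta$ has dimension at most $s$, as one
sees from a finite projection $S\to\P^2$ of degree $s$. It is a product of
algebras $K'[z]/(z^e)$, with $K'/K$ finite and separable. So its elements which
generate it as a $K$-algebra form a non-empty Zariski open set. The image of
$\cA/A_0$ is a complex subspace which spans it over $K$, and hence is Zariski
dense. Thus $z=A_1/A_0$ is a generator. By Nakayama's lemma, $1,z,\dots,z^s$
generate $\tilde\cO_\eta$ over $\cO_\eta$. The module in question is therefore
$A_0^s\tilde\cO_\eta$.
\end{proof}

\begin{lem}
\label{l_cones}
Let $\Gamma=\sum e_j\Gamma_j$ be an effective divisor on $X$. Let $W=\cL$, or let
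$W=P_1$ and assume that $\Gamma$ contains no $B_i$. Let $d_j$ be the degree of the
image of $\Gamma_j$ under $W$, and let $g_j$ be its genus. Then there are cones
$f_1,f_2$, with factors of type $(d_j,g_j,e_j)$ and with $L_0,L_1,L_2\in W$, such
that
\[
\fix\langle f_1,f_2\rangle=\Gamma+\Big(\sum e_jd_j\Big)\fix W .
\]
\end{lem}

\begin{proof}
In both cases, the rational map given by $W$ contracts no curve. It is an
embedding near the generic points of $\Gamma$, and no other prime divisor has the
same image as a component of $\Gamma$. General $L_0,L_1,L_2\in W$ give a general
linear projection of the image of $X$ to $\P^2$. It is \'etale at the generic
points of $\Gamma$, and maps the $\Gamma_j$ birationally onto distinct curves
$\{p_j=0\}$. For the corresponding cone,
\[
\dv f=\Gamma+\Big(\sum e_jd_j\Big)\fix W+\Gamma',
\]
where $\Gamma'$ is effective and contains no member of any finite set of prime
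divisors prescribed in advance. Choose $f_1$ first, and then choose $f_2$ so that
the two divisors $\Gamma'$ have no common component.
\end{proof}

\subsection{The upper bound}

\begin{thm}
\label{t_upper}
There is $c_2$ such that $\irr(\Ch_d)\leq\exp(c_2d^{3/2}\log d)$ for all $d\geq2$.
\end{thm}

\begin{proof}
Every effective cycle is a sum of integral curves, and addition of cycles is a
morphism. There are at most $2^d$ partitions $d=\sum d_i$, and
$\sum d_i^{3/2}\leq d^{3/2}$ for each. So it suffices to cover the integral curves
of degree $d$ by $(2d)^{O(d^{3/2})}$ irreducible subsets of $\Ch_d$.

Proposition \ref{p_small} does this for the curves of genus at most
$d\lceil\sqrt{6d}\,\rceil$. Let $C$ have larger genus. We keep the notation above,
and write $C\sim D+jH$ as in Lemma \ref{l_descent}.

\subsubsection*{Step 1.}
We encode $D$ by cones. Write $D=D_0+\sum n_iB_i$, where $D_0$ contains no $B_i$.
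All multiplicities in $D$ are at most $d$. By Lemma \ref{l_cones} with $W=\cL$ and
Lemma \ref{l_adj}(b), there are cones $b_1,b_2$ of length at most $3s^3$ with
\[
\fix\langle b_1,b_2\rangle=\sum n_iB_i+e\Delta,\qquad0\leq e\leq ds^3 .
\]

Choose $A_0,A_1$ as in Lemma \ref{l_adj}(c), and put $E=\dv A_0-\Delta$. This
divisor contains no $B_i$. Its image lies in the complete intersection
$\{F=A_0=0\}$. So the degrees of its components have sum at most $s^2$, and their
genera have sum at most $s^3$. By Lemma \ref{l_cones} with $W=P_1$, there are cones
$f_1,f_2$ of length at most $d+sd+s^2+s^3$ with
\[
\fix\langle f_1,f_2\rangle=D_0+(s+e-1)E .
\]
Put
\[
U=\langle A_0,A_1\rangle^s\,\langle f_1,f_2\rangle\,\langle b_1,b_2\rangle,
\qquad T=A_0^sf_1b_1\in U .
\]
Adding the fixed parts, we obtain
\begin{equation}
\label{e_fix}
\fix U-\Delta=D+(s+e-1)\dv A_0 .
\end{equation}

\subsubsection*{Step 2.}
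We recover the linear system $|C|$ from $F$, $T$ and $U$. Put
\[
\Phi=\dv T-\fix U+\Delta .
\]
Then $\Phi\geq\Delta$. By (\ref{e_fix}), we have $\Phi+C\sim kH$ with
$k=\deg T-(s+e-1)(s-1)+j$. Since $\Phi+C$ is effective and non-zero, $k\geq1$.
Define
\[
V=\{G\in P_k\mid GU\subset(F,T)\}.
\]

Let $G\in P_k\setminus(F)$. The ideal $(F,T)$ is unmixed or is the unit ideal. So
$G\in V$ if and only if $GU/T$ is regular at each point $\eta\in S$ of codimension
one. By Lemma \ref{l_adj}(c), $GU/T$ generates an $\tilde\cO_\eta$-module over
$\cO_\eta$. Such a module lies in $\cO_\eta$ if and only if it lies in the
conductor. Hence
\[
G\in V\iff\dv G+\fix U-\dv T\geq\Delta\iff\dv G\geq\Phi .
\]
Conversely, every member of $|kH|$ which contains $\Phi$ is the divisor of a
section of $\fc(k)\subset\cO_S(k)$, hence of a form. Therefore, the divisors
$\dv G-\Phi$, for $G\in V\setminus(F)$, are exactly the members of $|C|$.

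One member is $C$. Another is the sum of $D$ and $j$ general plane sections, and
its image in $\P^3$ does not contain $C$, since $\deg D<d$. As
$[F=G=0]=\nu_*\dv G$, the largest cycle common to all the $[F=G=0]$ is
$\nu_*\Phi$. Moreover,
\begin{equation}
\label{e_C}
C=[F=G=0]-\nu_*\Phi\qquad\text{for some }G\in V\setminus(F).
\end{equation}

\subsubsection*{Step 3.}
We count the families. Fix $s$, $k$ and the numerical types of the four cones. This
is a list of $O(d^{3/2})$ integers, each at most $(2d)^{O(1)}$. So there are
$(2d)^{O(d^{3/2})}$ possible lists.

Let $Y$ be the product of $P_s\times P_{s-1}^2$, which contains $(F,A_0,A_1)$, with
the parameter spaces of the four cones. We impose no relation between these
factors. Since $s^3=O(d^{3/2})$, the estimates (\ref{e_cone}) give
\[
\dim Y=O(d^{3/2}),\qquad\deg Y\leq(2d)^{O(d^{3/2})}.
\]
The form $T$ and the $4(s+1)$ products $U_i$ which span $U$ are polynomial functions
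of $y\in Y$. The space $V$ is the projection to $P_k$ of the kernel of
\[
M_y:(G,(\alpha_i,\beta_i)_i)\mapsto(GU_i-\alpha_iF-\beta_iT)_i,
\]
where $\alpha_i,\beta_i$ are forms of the appropriate degrees. Thus $(F,M_y)$ is a
family of linear systems of size $(2d)^{O(1)}$ over $Y$, and it depends only on the
fixed list. By (\ref{e_C}), $C$ is one of its cycles. Lemma \ref{l_count} now gives
the required cover.
\end{proof}

The theorem of the introduction follows from Theorem \ref{t_lower}, Lemma
\ref{l_hc} and Theorem \ref{t_upper}.

\begin{rem}
The growth with the genus is determined to the same precision. By Lemma \ref{l_hc}
and Proposition \ref{p_small}, we have $\irr(H_{d,g})\leq(2d)^{O(d+g)}$. Together
with Ein's theorem for $d\geq g+3$, this gives
$\max_d\irr(H_{d,g})\leq\exp(O(g\log g))$ for $g\geq2$. By Theorem \ref{t_lower},
this maximum is at least $\exp(cg)$ for some $c>0$ and infinitely many $g$.
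\end{rem}


\end{document}
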